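\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\centerline{\bf \large INTERPOLATION ON CANONICAL MODELS}

\bigskip

\centerline{\small KAWAMATA'S BASE POINT FREE THEOREM FOR ANY NUMBER OF POINTS}

\bigskip
\bigskip

{\noindent \small A{\scriptsize BSTRACT}. Let $X$ be an $n$-dimensional projective manifold with big and nef canonical bundle. We prove that $mK_X$ separates any $k$ points of the canonical model once $m>1+k+k^{1/2}+\dots+k^{1/n}$. This bound is optimal up to $O(\sqrt{n+k})$, and for $k=1$ we find the exact threshold in every dimension $n\geq 2$. Both results come from an interpolation criterion on klt pairs which is sharp for complete intersections of divisors of equal degree.}

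{\footnotesize \tableofcontents}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Let $X$ be a complex projective manifold whose canonical bundle is big and nef. Kawamata's theorem \cite{K, KM} says that $|mK_X|$ is free for all large $m$, and Song \cite{S} gave an analytic proof of semi-ampleness through K\"ahler-Einstein metrics. These systems map $X$ birationally onto its canonical model $X_{can}$. The singularities of $X_{can}$ are canonical, and $K_{X_{can}}$ is an ample Cartier divisor which pulls back to $K_X$. We say that a line bundle $M$ \emph{separates} a finite subscheme $T$ if $H^0(M)\to H^0(M|_T)$ is surjective. Freeness is the case of one point. We ask how large $m$ must be for any given number of points.

The qualitative theory has since been extended in several directions, see \cite{HX, O2, GSS}. The first effective form of Kawamata's theorem is due to Koll\'ar \cite{Ko1}. For an ample line bundle $L$ on a manifold, Angehrn and Siu \cite{AS} proved that $K_X+mL$ separates $k$ points if $m\geq \frac12(n^2+2kn-n+2)$, and Koll\'ar \cite{Ko2} carried their method over to klt pairs. The bound for one point was lowered by Heier \cite{He}, Ghidelli-Lacini \cite{GL} and Han \cite{H}. The recent preprint \cite{O1} reaches Fujita's conjectured value $n+1$ on manifolds, so $(n+2)K_X$ is free when $K_X$ is ample. Our main result allows $K_X$ to be big and nef and treats all $k$ at once. Its bound is asymptotic to the sum $n+k$.

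\begin{theorem}\label{main1}
Let $X$ be an $n$-dimensional projective manifold with $K_X$ big and nef, and let $k\geq 1$. If
$$m>1+k+k^{1/2}+\dots+k^{1/n},$$
then $mK_{X_{can}}$ separates every set of $k$ points of $X_{can}$. In particular, $mK_X$ is globally generated for all $m\geq n+2$.
\end{theorem}

Let $m(n,k)$ be the least integer such that the conclusion on $k$ points holds for all such $X$ and all $m\geq m(n,k)$.

\begin{corollary}\label{cor1}
Let $n\geq 2$. Then $m(n,1)=2\lfloor n/2\rfloor+2$, and there is an absolute constant $C$ such that for all $k$,
$$2\lfloor n/2\rfloor+k+1\ \leq\ m(n,k)\ \leq\ n+k+C\big(\sqrt k+\log k\log n\big).$$
\end{corollary}

We do not determine $m(n,k)$ exactly for $k\geq 2$. Kawamata's theorem is used to pass to $X_{can}$, where we apply the following criterion.

\begin{theorem}\label{main2}
Let $(Y,\Delta)$ be a projective klt pair of dimension $n$, $L$ an ample $\Q$-Cartier $\Q$-divisor and $T\subset Y$ a finite set. Let $\gamma_1\geq\dots\geq\gamma_n>0$ satisfy
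$$\#(T\cap Z)\leq \gamma_d^{\,d}\,(L^d\cdot Z)$$
for every subvariety $Z$ of dimension $d\geq 1$. If $M$ is a Cartier divisor and $M-(K_Y+\Delta+tL)$ is nef for some
$$t>\gamma_1+\dots+\gamma_n,$$
then $M$ separates $T$.
\end{theorem}

The method of Angehrn and Siu requires $t>\sum d\gamma_d$. Our inequality for $t$ cannot be relaxed on any canonical model, see 7.3. For one point on a surface, a criterion of this shape goes back to Ein and Lazarsfeld \cite{EL}. Theorem \ref{main2} also applies to the general base point free theorem, and so to Calabi-Yau manifolds.

\begin{theorem}\label{main3}
Let $(X,\Gamma)$ be a projective klt pair and $D$ a nef Cartier divisor such that $aD-(K_X+\Gamma)$ is big and nef for a rational $a>0$. Let $f:X\to Y$ be the contraction defined by $D$, write $D=f^*L$, and let $n=\dim Y$. Then $mL$ separates any $k$ points of $Y$ if $m>a+\sum_{d=1}^nk^{1/d}$. In particular, $|mD|$ is free for $m>a+n$.
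\end{theorem}

We produce singular divisors by minimizing a functional of filtrations. It is a finite dimensional relative of the $H$-invariant from the theory of the K\"ahler-Ricci flow \cite{DS, HL}, and the divisors are weighted forms of the basis type divisors of \cite{FO, BJ}. As we recall it, the proof in \cite{O1} for one smooth point also minimizes an exponential sum of vanishing orders and excludes positive dimensional centers by counting monomials. We claim no novelty for that strategy, although we use no result of \cite{O1}. Specialization from general points is taken from \cite{AS}. Lemma \ref{common} is a form of the summation formula \cite{M, T}, which was brought into valuative minimization problems in \cite{XZ}.

Three further devices give the stated bounds. A convex hull construction handles all points of $T$ together. Summing over all degrees on an affine chart makes the first variation local to each center, and lowers the degree of the resulting divisor. Finally, we couple $n$ filtrations with very different weights, so that the $i$-th one contributes only as much degree as it would on an $i$-dimensional variety.

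\section{Valuations and filtrations}

In Sections 2--5 we keep the data of Theorem \ref{main2}, and $k=\#T\geq 1$. After rescaling $L$, $t$ and the $\gamma_d$, we assume that $L$ is very ample. After increasing the $\gamma_d$ slightly, we assume that they are rational and strictly decreasing, and that for some $\beta>1$,
\begin{equation}\label{margin}
\gamma_d^{\,d}\,(L^d\cdot Z)\geq\beta^{2d}\,\#(T\cap Z)\qquad (d=\dim Z\geq 1).
\end{equation}
Put $\gamma_{n+1}=0$ and $\delta_i=\gamma_i-\gamma_{i+1}>0$, so that $\sum i\delta_i=\sum\gamma_i$. Fix $\eta\in(0,1)$ with $\sum\gamma_i+3\eta\gamma_1<t$, and an integer $\nu$ with $\nu\eta\geq n+2$. The letter $C$ denotes constants depending only on these data. Finally, $N$ is an integer which is sufficiently large in terms of these data, and $\ell=\lceil\log^2N\rceil$.

Choose $H\in|L|$ disjoint from $T$. Let $U=Y\setminus H$ and $R_l=H^0(Y,lH)\subset\mathcal O(U)$. For $0\neq f\in\mathcal O(U)$, let $\deg f$ be the least $l$ with $f\in R_l$, and let $\Div f=\dv f+(\deg f)H$. If $Z$ is a subvariety of dimension $d$ and degree $b=L^d\cdot Z$ which meets $U$, then
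\begin{equation}\label{hilb}
\dim R_l|_Z\leq bl^d+d+1,\qquad\text{and}\qquad \dim R_l|_Z\geq b\,(l-b)^d/d!\quad\text{for } l\geq b.
\end{equation}
The first bound holds because a nondegenerate variety has degree greater than its codimension. The second follows by projecting $Z$ birationally to a hypersurface.

A \emph{valuation} will mean a quasi-monomial valuation \cite{JM}. It is given by positive weights on components $E_1,\dots,E_q$ of a simple normal crossing divisor on a log resolution of $(Y,\Delta)$, and by a component $S$ of $\bigcap E_h$. Its center $Z(v)$ is the image of $S$, and its log discrepancy $A(v)$ is the weighted sum of those of the $E_h$. We allow $q=0$, which gives $v=0$ and $Z(v)=Y$. If $(Y,\Delta+D)$ is lc at a point of $Z(v)$, then $v(D)\leq A(v)$. If moreover equality holds and $v\neq0$, then $Z(v)$ is an lc center. We refer to \cite{L} for multiplier ideals.

\begin{lemma}\label{tie}
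Let $0\leq D\sim_\Q sL$, and let $Z$ be an lc center of $(Y,\Delta+D)$ at whose generic point the pair is lc. Let $0\leq B\sim_\Q L$ contain $Z$ but no lc center strictly containing $Z$. For $0<\theta'\ll\theta\ll1$, the variety $Z$ is a component of the non-klt locus of $\Delta+(1-\theta')D+\theta B$. Moreover, $Z$ has degree at most $C(s+1)^n$.
\end{lemma}

\begin{proof}
On a log resolution, a divisor whose image strictly contains $Z$ either is not an lc place or does not occur in the pullback of $B$. In both cases its new log discrepancy is positive. That of an lc place over $Z$ becomes negative. This proves the first claim. A divisor $B$ as above exists since $L$ is ample. By Nadel vanishing and Castelnuovo-Mumford regularity, the new multiplier ideal twisted by $bL$ is globally generated for some $b\leq C(s+1)$. B\'ezout's theorem gives the second claim.
\end{proof}

\begin{lemma}\label{common}
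Fix $y\in U$ and finitely many nonzero functions in $\mathcal O(U)$. Let $\mathcal D$ be a nonempty set of nonnegative rational combinations of their divisors, closed under rational convex combinations. Suppose that $(U,\Delta+D)$ is not klt at $y$ for any $D\in\mathcal D$. Then there is a valuation $v\neq0$ with $y\in Z(v)$ and $v(D)\geq A(v)$ for all $D\in\mathcal D$.
\end{lemma}

\begin{proof}
We first claim that if $(U,\Theta,(\mathfrak a+\mathfrak b)^c)$ is klt at $y$, then so is $(U,\Theta,\mathfrak a^s\mathfrak b^{c-s})$ for some rational $s\in[0,c]$. On a log resolution, write the divisors of $\mathfrak a+\mathfrak b$, $\mathfrak a$, $\mathfrak b$ as $F$, $F+F_1$, $F+F_2$, where $F_1$ and $F_2$ are effective and disjoint. The boundary induced by the second pair is $\Theta'+sF_1+(c-s)F_2$, where $\Theta'$ has coefficients less than $1$ near the fiber over $y$. By the connectedness theorem \cite[Theorem 5.48]{KM}, the components of coefficient at least $1$ meeting this fiber lie all in $F_1$ or all in $F_2$. So the non-klt values of $s$ form two disjoint closed sets, the first missing $0$ and the second missing $c$. These cannot cover $[0,c]$, which proves the claim.

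Now take $D_1,\dots,D_q\in\mathcal D$ and write $bD_h=\dv f_h$. Repeated use of the claim shows that $(U,\Delta,(f_1,\dots,f_q)^{1/b})$ is not klt at $y$. Hence some divisorial $v$ with $y\in Z(v)$ has $v(D_h)\geq A(v)$ for all $h$. Fix a log resolution of $\Delta$ and the given functions, and replace $v$ by the monomial valuation with the same values on its boundary components. This preserves $v(D_h)$, does not increase $A(v)$, and can only enlarge the center. The valuations of this kind with $A(v)=1$ and $y\in Z(v)$ form a compact set. The lemma follows from the finite intersection property.
\end{proof}

A \emph{filtration} on a finite dimensional space $V$ is a function $G:V\setminus\{0\}\to\mathbb R$ such that, with $G(0)=\infty$, every $\{G\geq\lambda\}$ is a subspace. We put $\gr^\lambda V=\{G\geq\lambda\}/\{G>\lambda\}$. A basis is \emph{compatible} with $G$ if each of these subspaces is spanned by a part of it. Any two filtrations have a common compatible basis.

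Let $\mu$ be a positive integer and $G$ a filtration on $R_{\ell\mu}$. For a basis $(s_j)$ compatible with $G$ and with the subspaces $R_l$, put
$$\Phi_\mu(G)=\sum_je^{-\deg s_j/\mu-G(s_j)}\ \geq\ e^{-G(1)}.$$
Let $\rho_l=e^{-l/\mu}-e^{-(l+1)/\mu}$ for $0\leq l<\ell\mu$, and $\rho_{\ell\mu}=e^{-\ell}$. Then $\sum_{l'\geq l}\rho_{l'}=e^{-l/\mu}$. Hence, for arbitrary bases $\mathcal B_l$ of $R_l$,
\begin{equation}\label{levels}
\Phi_\mu(G)=\sum_l\rho_l\sum_\lambda e^{-\lambda}\dim\gr^\lambda R_l\ \leq\ \sum_l\rho_l\sum_{f\in\mathcal B_l}e^{-G(f)}.
\end{equation}
In particular $\Phi_\mu$ is strictly decreasing in $G$. We parametrize filtrations by a complete flag $F_\bullet$ and \emph{values} $\lambda_1\geq\lambda_2\geq\cdots$. With $\lambda_0=\infty$, the middle inner sum in (\ref{levels}) is $\sum_j(e^{-\lambda_j}-e^{-\lambda_{j-1}})\dim R_l/(R_l\cap F_{j-1})$. So $\Phi_\mu$ is lower semicontinuous. For fixed values it has finite range and is Zariski lower semicontinuous.

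\section{A variational problem}

Fix $1\leq p\leq n$ and positive weights $\epsilon_p,\dots,\epsilon_n$ with $\epsilon_n=1$. Neither the constants $C$ nor the choice of $N$ will depend on the weights.

\begin{definition}
A \emph{$p$-system} consists of integers $\mu_i\in[N,N^\nu]$ and filtrations $G_i$ on $R_{\ell\mu_i}$, for $p\leq i\leq n$. A \emph{majorant} is a tuple $\bv=(v,a_p,\dots,a_n)$ of a valuation and real numbers such that
$$\sum_ia_i\geq A(v),\qquad G_i\leq G_i^{\bv}:=\frac1{\epsilon_i}\Big(\frac{\delta_i}{\mu_i}v-a_i\Big).$$
It is \emph{strict} if $G_i<G_i^{\bv}$ on nonzero elements for all $i$. The system is \emph{admissible at $y\in U$} if it has a majorant whose center contains $y$, and \emph{admissible} if this holds at every point of $T$. We put
$$\cH=\sum_i\epsilon_i\big(\log\Phi_{\mu_i}(G_i)-(i+\eta)\log\mu_i\big).$$
\end{definition}

Adding constants $c_i$ to the $G_i$, with $\sum\epsilon_ic_i=0$, changes neither $\cH$ nor admissibility.

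Choose bases $(s_{ij})_j$ compatible with the $G_i$. Let $\Sigma$ be the set of $w=(w_{ij})$ with $w_{ij}\geq0$ and $\sum_jw_{ij}=1$ for each $i$. Put
$$D_w=\sum_{i,j}\frac{\delta_i}{\mu_i}w_{ij}\Div s_{ij},\qquad g(w)=\sum_{i,j}\epsilon_iw_{ij}G_i(s_{ij}).$$
Let $Q_y\subset\Sigma$ be the compact convex set where $(Y,\Delta+D_w)$ is lc at $y$. For every majorant whose center meets $U$,
\begin{equation}\label{weak}
v(D_w)-A(v)\ \geq\ g(w)+\sum_{i,j}\epsilon_iw_{ij}\big(G_i^{\bv}(s_{ij})-G_i(s_{ij})\big)\ \geq\ g(w).
\end{equation}

\begin{lemma}\label{dual}
The following are equivalent.
\begin{enumerate}
\item The system is admissible at $y$.
\item $g\leq0$ on $Q_y$.
\item $g(w)\leq0$ for every rational $w$ such that $(Y,\Delta+D_w)$ is klt at $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{weak}), (1) implies (2), which implies (3). Assume (3). We first find $v$ with $y\in Z(v)$ and $v(D_w)-A(v)\geq g(w)$ on $\Sigma$. If $g\leq0$ on $\Sigma$, take $v=0$. Otherwise apply Lemma \ref{common} to the $D_w$ with $w$ rational and $g(w)>0$. The affine function $v(D_w)-A(v)$ is then nonnegative on $\Sigma\cap\{g\geq0\}$. By Farkas' lemma it is at least $cg$ on $\Sigma$ for some $c\geq0$. It is negative at a vertex given by basis elements not vanishing at $y$. So $c>0$, and we replace $v$ by $v/c$.

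Now put $a_i=\min_j\big(\delta_iv(s_{ij})/\mu_i-\epsilon_iG_i(s_{ij})\big)$. Evaluating at the vertex where these minima are attained gives $\sum a_i\geq A(v)$. The inequality $G_i\leq G_i^{\bv}$ holds on a basis compatible with $G_i$, hence everywhere.
\end{proof}

\begin{lemma}\label{exist}
Fix the $\mu_i$. Admissibility at $y$ is a closed condition on $y$, the flags and the values. For fixed values it is Zariski closed. The functional $\cH$ attains its minimum on the admissible systems.
\end{lemma}

\begin{proof}
Near a given flag, adapted bases can be chosen algebraically. For fixed rational $w$, the condition that $\Delta+D_w$ be klt at $y$ is Zariski open in $y$ and the bases, by inversion of adjunction (see \cite{Ko2}). So the first two claims follow from Lemma \ref{dual}(3).

The system with all $G_i=0$ is admissible. Take a minimizing sequence. Choose a majorant at each point of $T$, and increase $G_i$ to the minimum of the $G_i^{\bv}$. Then $G_i\geq G_i(1)$, since $v\geq0$ on $\mathcal O(U)$. Normalize $G_i(1)=0$ for $i<n$. As $\log\Phi_{\mu_i}(G_i)\geq-G_i(1)$, the numbers $-G_n(1)$ are bounded above. From $a_i\leq-\epsilon_iG_i(1)$ and $\sum a_i\geq A(v)\geq0$, all $a_i$ and $A(v)$ are bounded. The log canonical thresholds of the members of a fixed linear system have a positive lower bound, so $v$ is bounded on $R_{\ell\mu_i}\setminus\{0\}$. Thus the values of the $G_i$ are bounded. We conclude by compactness of flag varieties and lower semicontinuity.
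\end{proof}

From now on a \emph{minimizer} is an admissible $p$-system which minimizes $\cH$ over all choices, including the finitely many choices of the $\mu_i$.

\begin{lemma}\label{struct}
A minimizer has a set $\cV$ of at most $k$ majorants with the following properties.
\begin{enumerate}
\item Each center meets $T$, the centers cover $T$, and the center of one member is never contained in that of another.
\item Each member is strict or has a center of degree at most $C\ell^n$.
\item $G_i=\min_{\bv\in\cV}G_i^{\bv}$ for all $i$. In particular $G_i\geq G_i(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y\in T$. If $g<0$ on $Q_y$, we may add a small constant to each $G_i$ and still apply Lemma \ref{dual}. This gives a strict majorant at $y$. Otherwise $g(w)=0$ for some $w\in Q_y$, and any majorant at $y$ has $v(D_w)=A(v)$ by (\ref{weak}). Its center is $Y$ or an lc center of $\Delta+D_w$. Since $Q_y$ is a rational polytope, such an lc center is also one for a rational $w\in Q_y$. As $D_w\sim_\Q sL$ with $s\leq\gamma_1\ell$, Lemma \ref{tie} gives (2). Keeping one majorant for each maximal center gives (1). The filtrations $\min_{\cV}G_i^{\bv}\geq G_i$ form an admissible system, so (3) follows from minimality.
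\end{proof}

For $\bv\in\cV$ and a fixed $i$, let $P_l^\lambda$ be the quotient of $\gr^\lambda R_l$, taken for $G_i$, by the classes of those $f$ with $G_i^{\bv}(f)>\lambda$. We define the \emph{mass} of $\bv$ by
$$\sigma_i(\bv)=\frac1{\Phi_{\mu_i}(G_i)}\sum_l\rho_l\sum_\lambda e^{-\lambda}\dim P_l^\lambda.$$
It is zero if $\bv$ is strict. Let $\cV'\subset\cV$, and let $G_n'$ be the minimum in Lemma \ref{struct}(3) after a small $\theta>0$ is subtracted from $G_n^{\bv}$ for all $\bv\in\cV'$. Apply (\ref{levels}) with bases of $\gr^\lambda R_l$ that contain a basis of the common kernel of the maps to these $P_l^\lambda$. This gives
\begin{equation}\label{lower}
\Phi_{\mu_n}(G_n')\leq\Phi_{\mu_n}(G_n)\Big(1+(e^\theta-1)\sum_{\bv\in\cV'}\sigma_n(\bv)\Big).
\end{equation}

\section{A priori estimates for minimizers}

We will show that large centers carry almost no mass. The proof rests on a counting lemma. Let $Z$ be a subvariety meeting $U$, of dimension $d\geq1$ and degree $b$. Let $z_1,\dots,z_r$ be very general points of $Z$, with local coordinates $x=(x_1,\dots,x_d)$ at each of them. Let $x'$ be further variables. Then $\mathcal O(U)$ acts on $\C[[x,x']]^{\oplus r}$ through its expansions on $Z$ at these points. For an element $f$ of this module, let $\omega(f)$ be the least degree in $x$ of a monomial occurring in $f$.

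\begin{lemma}\label{count}
Let $W_0,\dots,W_\Lambda$ be finite dimensional subspaces of $\C[[x,x']]^{\oplus r}$ with $R_qW_l\subset W_{l+q}$ for $l+q\leq\Lambda$. Put $W_l=0$ for $l<0$ and $c=b+r(d+1)$. Then each $W_l$ has a basis $(f_j)$ with
$$\sum_j\omega(f_j)+\frac d2\dim W_l\ \geq\ d\Big(\frac br\Big)^{1/d}\sum_{q>c}\dim W_{l-q}.$$
\end{lemma}

\begin{proof}
Label the monomial $x^\alpha x'^{\alpha'}$ of the $h$-th summand by $(h,\alpha,\alpha')$. Order the labels by $|\alpha|$, then by $h$, then lexicographically. The least label occurring in $f$ is its leading label. A space $W_l$ has exactly $\dim W_l$ leading labels, and we take one $f_j$ for each.

Let $\Gamma_q(h)\subset\mathbb N^d$ consist of the leading exponents at $z_h$ of those nonzero $\phi\in R_q|_Z$ with $\operatorname{ord}_{z_h}\phi=\omega(\phi)$. Its cardinality is
$$\sum_{u\geq0}\dim\big(\{\omega\geq u\}/\{\omega\geq u,\ \operatorname{ord}_{z_h}>u\}\big),$$
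computed in $R_q|_Z$. This is a constructible function on the irreducible variety $Z^r$. By symmetry its generic value is independent of $h$. The sum over $h$ is at least $\dim R_q|_Z$, so $\#\Gamma_q(h)\geq\frac1r\dim R_q|_Z$. Since $L$ is very ample, $R_{r(d+1)}$ contains functions with any prescribed leading exponent in $\{0,1\}^d$ at $z_h$ and with order greater than $d$ at the other points.

Fix $h$ and $\alpha'$, and let $B_l$ be the set of $\alpha$ such that $(h,\alpha,\alpha')$ is a leading label of $W_l$. Multiplying by the functions above, we get for $q>c$
$$B_l\supset B_{l-q}+\Gamma_{q-r(d+1)}(h)+\{0,1\}^d.$$
Put $\xi_l=(d!\,\#B_l)^{1/d}$ and $\kappa=(b/r)^{1/d}$. The Brunn-Minkowski inequality for unions of unit cubes and (\ref{hilb}) give $\xi_l\geq\xi_{l-q}+\kappa(q-c)$ whenever $B_{l-q}\neq\emptyset$. Hence
$$\sum_{q>c}\#B_{l-q}\leq\frac1{d!}\int_0^{\xi_l/\kappa}(\xi_l-\kappa s)^d\,ds=\frac{\xi_l\,\#B_l}{(d+1)\kappa}.$$
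Among subsets of the positive orthant of given volume, the integral of the sum of the coordinates is least on a standard simplex. Applied to $B_l+[0,1]^d$, this gives
$$\sum_{\alpha\in B_l}\Big(|\alpha|+\frac d2\Big)\geq\frac d{d+1}\,\xi_l\,\#B_l.$$
Combine the two inequalities and sum over $h$ and $\alpha'$.
\end{proof}

The following is the main estimate of the paper.

\begin{proposition}\label{key}
Consider a minimizing $p$-system. If $\bv\in\cV$ has a center of dimension at least $p$, then $\sigma_n(\bv)\leq1/N$.
\end{proposition}

\begin{proof}
We may assume that $\bv$ is not strict. Let $Z$ be its center, $d=\dim Z$ and $r=\#(T\cap Z)$.

\medskip
\noindent{\it Step 1. A variation at general points.} Let $S$ be the stratum defining $v$, and let $z_1,\dots,z_r\in Z\cap U$ be general. Over each $z_h$ choose a point of $S$ at which $S\to Z$ is smooth and which lies on no further boundary component. There we take coordinates consisting of the equations of the divisors defining $S$, lifts $x_1,\dots,x_d$ of coordinates of $Z$ at $z_h$, and further coordinates. For $f\neq0$, the parts of lowest $v$-weight of its $r$ expansions form an element of $\C[[x,x']]^{\oplus r}$. We write $\omega(f)$ for the value of $\omega$ on it.

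Giving $x_1,\dots,x_d$ the additional weight $\theta>0$ defines valuations $v_h$ with center $z_h$ and $A(v_h)=A(v)+d\theta$. For small $\theta$ we have $\min_hv_h=v+\theta\omega$ on the finite dimensional spaces $R_{\ell\mu_i}$. Replace $\bv$ in $\cV$ by the tuples formed by $v_h$ and the numbers $a_i+d\theta\delta_i/\gamma_p$. Since $\sum_{i\geq p}\delta_i=\gamma_p$, the filtrations
$$G_i^\theta=\min\Big\{G_i^{\bv}+\frac{\theta\delta_i}{\epsilon_i}\Big(\frac\omega{\mu_i}-\frac d{\gamma_p}\Big),\ \min_{\bv'\neq\bv}G_i^{\bv'}\Big\}$$
form a system admissible at $z_1,\dots,z_r$ and on $T\setminus Z$.

We claim that for very general $(z_h)$ we have $\cH(G^\theta)\geq\cH(G)$ for all small rational $\theta$. The values of all these systems range over a countable set. Fix one choice of values. Consider the tuples in $(Z\cap U)^r$ for which some system with these values is admissible at the tuple and on $T\setminus Z$, and has $\cH<\cH(G)$. They form a Zariski closed set, by Lemma \ref{exist}, the semicontinuity of $\Phi$, and projectivity of flag varieties. By minimality this set misses the tuple $T\cap Z$, so it is a proper subset. This proves the claim.

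\medskip
\noindent{\it Step 2. The first variation.} Fix $i$. Let $W_l^\lambda\subset\gr^\lambda R_l$ consist of the classes of those $f$ with $G_i^{\bv'}(f)>\lambda$ for all $\bv'\neq\bv$. By Lemma \ref{struct}(3), it injects into $P_l^\lambda$. Taking the part of the relevant $v$-weight embeds $W_l^\lambda$ in $\C[[x,x']]^{\oplus r}$. All our valuations are nonnegative on $\mathcal O(U)$, so for each $\lambda$ these spaces satisfy the hypothesis of Lemma \ref{count}.

A variety of degree $b$ is cut out as a set by equations of degree $b$. By Lemma \ref{struct}, there is thus $u\in R_{c'}$ with $c'\leq C\ell^n$ which vanishes on the centers of all nonstrict $\bv'\neq\bv$, but not on $Z$. Multiplication by $u$ shows that $\dim W_l^\lambda\geq\dim P_{l-c'}^\lambda$. Since $\gamma_p\geq\gamma_d$, Lemma \ref{count} and (\ref{margin}) give a basis $(f_j)$ of $W_l^\lambda$ with
\begin{equation}\label{gain}
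\Omega_l^\lambda:=\sum_j\omega(f_j)\ \geq\ \frac{d\beta^2}{\gamma_p}\sum_{q\geq c_0}\dim P_{l-q}^\lambda-\frac d2\dim P_l^\lambda,\qquad 1\leq c_0\leq C\ell^n.
\end{equation}

Add to $(f_j)$ a basis of the kernel of $\gr^\lambda R_l\to P_l^\lambda$, complete to a basis of $\gr^\lambda R_l$, and lift to $R_l$. For small $\theta$, the value of $G_i^\theta-\lambda$ is $\frac{\theta\delta_i}{\epsilon_i}(\omega(f_j)/\mu_i-d/\gamma_p)$ on $f_j$ and is $0$ on the second group. On the remaining $\dim P_l^\lambda-\dim W_l^\lambda$ elements it is at least $-\theta\delta_id/(\epsilon_i\gamma_p)$. Insert these bases in (\ref{levels}) and let $\theta\to0$. Step 1 gives
\begin{equation}\label{first}
\sum_i\delta_iJ_i\leq0,\qquad J_i=\frac1{\Phi_{\mu_i}(G_i)}\sum_l\rho_l\sum_\lambda e^{-\lambda}\Big(\frac{\gamma_p\Omega_l^\lambda}{d\mu_i}-\dim P_l^\lambda\Big).
\end{equation}

\medskip
\noindent{\it Step 3. Summation over the degrees.} Write $\mu=\mu_i$ and $m_l=\Phi_\mu(G_i)^{-1}\sum_\lambda e^{-\lambda}\dim P_l^\lambda$, so that $\sigma_i(\bv)=\sum\rho_lm_l$. Since $G_i\geq G_i(1)$, we have $m_l\leq\dim R_{\ell\mu}\leq C(\ell N^\nu)^n$. Therefore
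$$\sum_{l>\ell\mu-c_0}\rho_lm_l\leq Ce^{-\ell}(\ell N^\nu)^n\leq N^{-2}.$$
As $\rho_l\leq e^{-l/\mu}/\mu$ for $l<\ell\mu$, it follows that
$$\frac1\mu\sum_l\rho_l\sum_{q\geq c_0}m_{l-q}=\frac1\mu\sum_{l\leq\ell\mu-c_0}e^{-(l+c_0)/\mu}m_l\geq e^{-c_0/\mu}\big(\sigma_i(\bv)-N^{-2}\big).$$
Now $c_0/\mu\leq C\ell^n/N$ is small, so (\ref{gain}) yields
$$J_i\geq\Big(\beta^2e^{-c_0/\mu}-1-\frac{\gamma_p}{2\mu}\Big)\sigma_i(\bv)-\beta^2N^{-2}\geq(\beta-1)\sigma_i(\bv)-\beta^2N^{-2}.$$
By (\ref{first}), $\sigma_n(\bv)\leq CN^{-2}\leq1/N$.
\end{proof}

We now choose the weights.

\begin{lemma}\label{weights}
There are weights $\epsilon_n=1,\epsilon_{n-1},\dots,\epsilon_1>0$ such that, for each $p$, every minimizing $p$-system has $\mu_i>N$ for all $i\geq p$.
\end{lemma}

\begin{proof}
Let $p=n$. An admissible system has $G_n(1)\leq0$, so $\cH\geq-(n+1)\log N$ if $\mu_n=N$. The system with $G_n=0$ and $\mu_n=N^\nu$ has $\Phi\leq C\mu_n^n$. For it, $\cH\leq C-\nu\eta\log N<-(n+1)\log N$. This settles the case $p=n$.

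Let $p<n$, and suppose that the weights are chosen for $i>p$. Let $h(\mu_{p+1},\dots,\mu_n)$ be the minimum of $\cH$ on admissible $(p+1)$-systems with the given $\mu_i$, and let $h_0=\min h$. In an admissible $p$-system normalize $G_p(1)=0$. Then every majorant has $a_p\leq0$, so omitting $G_p$ leaves an admissible system. Hence
\begin{equation}\label{below}
\cH\geq h(\mu_{p+1},\dots,\mu_n)-\epsilon_p(n+1)\log\mu_p.
\end{equation}

For an upper bound, take a minimizing $(p+1)$-system. Let $\cV'\subset\cV$ consist of the members which are strict or have a center of dimension greater than $p$. Put $\mu_p=N^\nu$ and $B=\log\dim R_{\ell\mu_p}\leq C\log N$. For $\bv\in\cV'$, set $a_p=-\epsilon_pB$ and increase $a_n$ by $\epsilon_pB$. For the other members set $a_p=0$. The minima of the resulting $G_i^{\bv}$ form an admissible $p$-system.

Let $\epsilon_p$ be small. By (\ref{lower}) and Proposition \ref{key}, the term $\log\Phi_{\mu_n}$ has increased by at most $2\epsilon_pBk/N\leq\epsilon_p$. Moreover $G_p\geq0$, and $G_p\geq B$ on the functions vanishing on all centers of $\cV\setminus\cV'$. These centers have dimension at most $p$ and degree at most $C\ell^n$. So (\ref{hilb}) and (\ref{levels}) give $\Phi_{\mu_p}(G_p)\leq C\ell^n\mu_p^p$. For this system,
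$$\cH\leq h_0+\epsilon_p(C\log\ell-\nu\eta\log N)<h_0-\epsilon_p(n+1)\log N.$$
Comparing with (\ref{below}), every minimizer has $\mu_p>N$. The function $h$ has finite domain, so for small $\epsilon_p$ every minimizer also has $h(\mu_{p+1},\dots,\mu_n)=h_0$. By induction $\mu_i>N$ for $i>p$.
\end{proof}

\section{Local freeness}

Fix these weights and a minimizing $1$-system. Let $\cV'\subset\cV$ consist of the members with positive dimensional center, and form $G_n'$ as in (\ref{lower}). Choose bases $(s_{ij})$ compatible with the $R_l$ and with $G_i$. For $i=n$ choose the basis compatible with the $R_l$ and with $G_n'$. It is then compatible with $G_n$, because $\theta$ is small. Define $w^*\in\Sigma$ by
$$w^*_{ij}=e^{-\deg s_{ij}/\mu_i-G_i(s_{ij})}/\Phi_{\mu_i}(G_i).$$
Let $I$ be the set of $j$ such that $G_n^{\bv}(s_{nj})=G_n(s_{nj})$ for some $\bv\in\cV'$. These are exactly the indices at which $G_n'=G_n-\theta$. So (\ref{lower}) and Proposition \ref{key} give
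\begin{equation}\label{small}
\sum_{j\in I}w^*_{nj}\leq k/N.
\end{equation}
We have $D_w\equiv s(w)L$, where $s(w)=\sum_{i,j}\delta_iw_{ij}\deg s_{ij}/\mu_i$.

\begin{lemma}\label{cost}
$s(w^*)\leq\sum\gamma_i+2\eta\gamma_1$.
\end{lemma}

\begin{proof}
Fix $i$ and write $\mu=\mu_i$. By Lemma \ref{weights}, we may replace $\mu$ by $\mu-1$ and restrict $G_i$. The system stays admissible, since $v\geq0$. Put $x_j=\deg s_{ij}/\mu^2\leq\ell/N$. By minimality,
$$\sum_jw^*_{ij}e^{-x_j}\geq\frac{\Phi_{\mu-1}(G_i)}{\Phi_\mu(G_i)}\geq\Big(1-\frac1\mu\Big)^{i+\eta}\geq1-\frac{i+\eta}\mu.$$
Since $1-e^{-x_j}\geq(1-\ell/N)x_j$, we get $\sum_jw^*_{ij}\deg s_{ij}/\mu\leq i+2\eta$. Multiply by $\delta_i$ and sum over $i$.
\end{proof}

\begin{lemma}\label{hull}
The point $w^*$ is a convex combination of points $w$, each of which lies in some $Q_y$ with $y\in T$ and has $g(w)=0$.
\end{lemma}

\begin{proof}
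Let $Q$ be the convex hull of $\bigcup_{y\in T}Q_y$, so $g\leq0$ on $Q$. Put
$$F_i(w)=-\sum_jw_{ij}\big(\log w_{ij}+\deg s_{ij}/\mu_i\big),$$
and let $w'$ maximize the concave function $\sum\epsilon_iF_i$ on $Q$. The set $Q$ contains a neighborhood in $\Sigma$ of the vertex given by the constant functions. Since $-x\log x$ has infinite slope at $0$, all $w'_{ij}$ are positive. Let $\tilde G_i$ be the filtration compatible with $(s_{ij})$ for which
$$\tilde G_i(s_{ij})=-\log w'_{ij}-\deg s_{ij}/\mu_i-F_i(w').$$
The first order condition at $w'$ says that the associated function $\tilde g$ is nonpositive on $Q$. So this system is admissible by Lemma \ref{dual}, and $\log\Phi_{\mu_i}(\tilde G_i)=F_i(w')$. By minimality,
$$\sum_i\epsilon_i\log\Phi_{\mu_i}(G_i)\leq\sum_i\epsilon_iF_i(w')=\sum_i\epsilon_i\log\Phi_{\mu_i}(G_i)+g(w')-\sum_{i,j}\epsilon_iw'_{ij}\log\frac{w'_{ij}}{w^*_{ij}}.$$
The last sum is nonnegative and vanishes only if $w'=w^*$. Hence $w^*=w'\in Q$ and $g(w^*)=0$. The lemma follows, as $g\leq0$ on each $Q_y$.
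\end{proof}

\begin{proposition}\label{local}
There are $y\in T$ and a section of $M$ which is nonzero at $y$ and vanishes on $T\setminus\{y\}$.
\end{proposition}

\begin{proof}
In the combination of Lemma \ref{hull}, the points $w$ with $(w_{nj})_j$ supported in $I$ have total coefficient at most $k/N$, by (\ref{small}). Since $s\geq0$ on $\Sigma$, Lemma \ref{cost} shows that one of the other points $w$ has
$$s(w)\leq s(w^*)/(1-k/N)<t.$$
Let $y\in T$ be such that $w\in Q_y$. By (\ref{weak}), $v(D_w)\geq A(v)$ for all $\bv\in\cV$, with strict inequality for $\bv\in\cV'$. The centers cover $T$. Thus $(Y,\Delta+D_w)$ is lc at $y$, and every point of $T$ at which it is lc is itself an lc center. On a log resolution these properties follow from finitely many rational linear equations and inequalities satisfied by $w$. So we may assume that $w$ is rational, keeping $s(w)<t$.

Choose $0\leq B\sim_\Q L$ containing $T$ but no positive dimensional lc center through $y$. Put $D=(1-\theta')D_w+\theta B$ with $0<\theta'\ll\theta\ll1$. Then $T$ lies in the non-klt locus of $\Delta+D$, and $y$ is an isolated point of this locus by Lemma \ref{tie}. The divisor $M-(K_Y+\Delta+D)$ is ample. By Nadel vanishing, the map
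$$H^0(Y,M)\to H^0\big(Y,M\otimes\mathcal O_Y/\mathcal J(\Delta+D)\big)$$
is surjective. Lift the element which is a generator at $y$ and zero elsewhere.
\end{proof}

\section{Global freeness and separation}

\begin{proof}[Proof of Theorem \ref{main2}]
The hypotheses pass to subsets of $T$. Let $y$ be as in Proposition \ref{local}. By induction $M$ separates $T\setminus\{y\}$, and the section found there adjusts the value at $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Take $Y=X_{can}$, $\Delta=0$ and $L=K_Y$. Since $L$ is ample and Cartier, $L^d\cdot Z\geq1$ for all $Z$. Apply Theorem \ref{main2} with $\gamma_d=k^{1/d}$ and $t=m-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The terms $k^{1/d}$ with $2\leq d<\log k$ add up to $O(\sqrt k)$, and $k^{1/d}\leq1+2(\log k)/d$ for $d\geq\log k$. This gives the upper bound for $m(n,k)$.

For a line bundle $D$ on $X$, the coefficient of $\binom m{n-1}$ in the binomial expansion of $\chi(mD)$ is an integer. By Riemann-Roch, this says that
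\begin{equation}\label{parity}
(n-1)D^n-K_X\cdot D^{n-1}\in2\mathbb Z.
\end{equation}
For odd $n$ we conclude that $K_X^n\geq2$. For one point we may then take $\gamma_1=\dots=\gamma_{n-1}=1$ and $\gamma_n=2^{-1/n}$, so $m=n+1$ suffices. Hence $m(n,1)\leq2\lfloor n/2\rfloor+2$.

For the lower bound, let $n$ be even and $q=n+3$. Consider
$$X=\{z^2=y^q+x_1^{2q}+\dots+x_n^{2q}\}\subset\mathbb P(1,\dots,1,2,q).$$
Its affine cone is smooth off the origin. As $q$ is odd, the ambient space has only two singular points, and $X$ misses them. So $X$ is smooth and $K_X=\mathcal O(1)$. The smooth curve $E=\{x_2=\dots=x_n=0\}$ has $K_E=\mathcal O(n)$, and $\mathcal O(1)$ has degree one on it. Take the product of $\lfloor k/2\rfloor$ general forms $y-cx_1^2$, times $x_1$ if $k$ is odd. It cuts out a set $T\subset E$ of $k$ distinct points with $(n+k)K_X|_E=K_E+T$. By the residue theorem, $(n+k)K_X$ does not separate $T$. For odd $n$, multiply the example of dimension $n-1$ by a curve of genus two.
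\end{proof}

\section{Generalizations and discussions}

\noindent{\it 7.1. Nef divisors and Calabi-Yau manifolds.} We prove Theorem \ref{main3}. By the base point free theorem \cite[Theorem 3.3]{KM}, $L$ is an ample Cartier divisor. There is a klt boundary $\Gamma'$ with $K_X+\Gamma'\sim_\Q f^*(aL)$. Ambro \cite[Theorem 0.2]{A} proved that when a projective klt pair is $\Q$-linearly trivial over the base of a contraction, its log canonical divisor is, up to $\Q$-linear equivalence, pulled back from that of a klt pair on the base. So there is a klt pair $(Y,\Delta)$ with $K_Y+\Delta\sim_\Q aL$. Now apply Theorem \ref{main2} with $\gamma_d=k^{1/d}$ and $t=m-a$. \qed

\medskip

If $X$ is a projective manifold with $c_1(X)=0$ and $D$ is big and nef, every $a>0$ is allowed. Thus $m>\sum k^{1/d}$ suffices, and $|mD|$ is free for $m\geq n+1$. For odd $n$ this is optimal, by the example above with $q=n+2$.

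\bigskip

\noindent{\it 7.2. Nonreduced subschemes.} The coefficient $1$ of $k$ persists for subschemes, with a larger error term.

\begin{corollary}
There is an absolute constant $C$ such that, in the setting of Theorem \ref{main1}, $mK_{X_{can}}$ separates every subscheme of length $k$ if $m\geq k+C(n\sqrt k+n^2)$.
\end{corollary}

\begin{proof}
Let $Y=X_{can}$ and let $T$ be the subscheme. Let $m_1$ be the least integer allowed by Theorem \ref{main1} for $k+1$ points. For $d\geq2$, let $m_d=(n+2)j_d$, where $j_d$ is least with $\binom{j_d+d}d>k$. The sections of $m_dK_Y$ restrict to a space of dimension greater than $k$ on every $d$-dimensional subvariety. For $d\geq2$ this holds because $(n+2)K_Y$ is ample and free. So we can successively choose sections of degrees $m_n,\dots,m_1$ which vanish on $T$ and have a finite common zero scheme. Since $Y$ is Cohen-Macaulay, their Koszul complex is a resolution. By Kawamata-Viehweg vanishing, $mK_Y$ separates this scheme for $m\geq2+\sum m_d$.

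Finally, $\sum_{d=2}^nj_d$ counts the pairs with $j\geq0$, $2\leq d\leq n$ and $\binom{j+d}d\leq k$. At most $2n$ of them have $j\leq1$, and $O(\sqrt k)$ have $j\geq2$.
\end{proof}

\bigskip

\noindent{\it 7.3. Complete intersections and the exact bound.} Let $Y$ be a Gorenstein klt variety and $sL$ a very ample divisor. Let $T$ be the intersection of $n$ general members of $|sL|$. By B\'ezout's theorem, the hypothesis of Theorem \ref{main2} holds with all $\gamma_d=s$. By the residue theorem, $K_Y+nsL$ does not separate $T$. So the conclusion fails at $t=\sum\gamma_d$. For $Y=\mathbb P^n$ and an integer $s\geq 1$, the theorem says that a finite set with at most $s^{\dim Z}\deg Z$ points on each subvariety $Z$ imposes independent conditions on forms of degree $n(s-1)$. This degree is best possible.

The examples of Section 6 suggest that $m\geq n+k+1$ is enough in Theorem \ref{main1}. Our argument falls short of this for $k\geq2$, because it allows the worst density $k^{1/d}$ to occur in every dimension $d$ at once.

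\end{document}
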